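\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode,url}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\rw}{\mathrm{rw}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\smdp}{\textsf{SMDP}}
\newcommand{\mlsc}{\textsf{MLSC}}
\newcommand{\smlsc}{\textsf{SMLSC}}
\newcommand{\imp}{\textsf{IMPROVE}}

\title{Near-Optimal Submodular Planning and Minimum Latency Cover\\ in Markov Decision Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A controller moves through a Markov decision process of size $n$ and is rewarded by a monotone submodular function of its trajectory. For every constant $\delta>0$ we give a polynomial time $O(\log^{1+\delta}n)$-approximation algorithm for this problem. The exponent is optimal: a ratio of $\log^{1-\delta}n$ is hard to achieve even when all transitions are deterministic. For horizon $H$, the previous guarantees were $O(H^{\delta})$ in polynomial time and $O(\log H)$ in quasi-polynomial time.

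We apply the algorithm to Stochastic Minimum Latency Submodular Cover, where the vertices hold independent random items and the goal is to cover many submodular functions early. We obtain an adaptive $O(\log\frac1\eps\cdot\log^{1+\delta}n)$-approximation, where $\eps$ is the smallest non-zero marginal value. Im, Nagarajan and van der Zwaan asked for any poly-logarithmic ratio on general metrics. Our ratio is nearly tight, and it holds even when the movement itself is random.
\end{abstract}

\section{Introduction}

Many search problems ask for a route that gathers information quickly. The value of information has diminishing returns, so it is usually modelled by a submodular function. Im, Nagarajan and van der Zwaan~\cite{INZ16} gave a poly-logarithmic approximation for covering several such functions along a path in a metric. They also treated random observations when there is no metric, and left the combination of the two as an open question.

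A route can be uncertain in two ways. What is found at a location may be random, and so may the result of a move. The second kind of uncertainty is the harder one. Algorithms for submodular routing either embed the metric into a tree~\cite{GKR00,CZ05} or guess vertices of the optimal path~\cite{CP05}. A Markov decision process has no underlying metric, and its optimal policy has no single path to guess. This paper handles both kinds of uncertainty in polynomial time, with ratios that match the known hardness up to a factor $\log^{\delta}n$ for any $\delta>0$.

\subsection{Problem Definitions}

A \emph{process} has a finite set $V$ of states. Each state $v$ has a set of actions. Action $a$ has a cost $c(v,a)\ge0$ and an explicitly given distribution of the next state. A \emph{policy} chooses actions, possibly at random and using the whole history, and eventually stops. We only consider policies that stop with probability one and have finite expected cost. For a policy $\pi$, we write $c(\pi)$ for its total cost and $f(\pi)$ for the value of $f$ on the set of visited states. For a function $T$ on single states, $T(\pi)$ is its value at the last state. All three are random variables.

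Set functions are monotone and submodular, and are given by value oracles. We write $f(A\mid B)=f(A\cup B)-f(B)$.

\medskip\noindent
\textbf{Submodular Markov Decision Process (\smdp).} We are given a process, an initial distribution, a horizon $H$ in unary, and a non-negative function $f$ on sets of states and actions. The goal is a policy that maximizes the expected value of the states and actions occurring in the first $H$ steps. Here $n$ is the product of $H$ and the numbers of states and actions. With deterministic transitions this is Submodular Orienteering~\cite{CP05,RZ26}.

\medskip\noindent
\textbf{Stochastic Minimum Latency Submodular Cover (\smlsc).} We are given a process with $n$ states and a root $r$. Action $a$ at $v$ takes time $c(v,a)\ge1$. Each state $v$ holds an item $X_v$ from a finite domain $\Delta$. The items are independent, with given distributions. An item is revealed at the first visit to its state and never changes.

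There are $m$ functions $f_i:2^\Delta\to[0,1]$. Function $f_i$ is \emph{covered} once it has value $1$ on the revealed items. We are given $\eps>0$ such that $f_i(A)<1$ implies $f_i(A)\le1-\eps$; the smallest non-zero marginal value has this property. The goal is an adaptive policy from $r$ that minimizes the expected sum of the cover times. We assume that the optimum $\opt$ is finite.\footnote{In~\cite{INZ16} a function that is never covered is charged until everything has been seen. To model this, label items by their states and replace $f_i$ by $1-(1-f_i)(1-k/n)$, where $k$ counts the labels seen~\cite{GB11}. This replaces $\eps$ by $\eps/n$.}

Let $\rho(v)$ be the least expected time needed to reach $r$ from $v$. The process is \emph{$\gamma$-returnable} if $\rho$ is finite and every action satisfies
\[
\Ex[\rho(\text{next state})]\ \le\ \rho(v)+\gamma\, c(v,a).
\]
Every metric is $1$-returnable, and so is every process with a unit-time reset action. Some such condition is necessary. Consider a directed graph in which a path picks one literal for each variable of a formula and can go back only at exponential cost. With one function per clause, any polynomial approximation ratio would decide satisfiability.

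The case of a metric with deterministic items is Minimum Latency Submodular Cover (\mlsc). The case of a metric with random items is the open problem of~\cite{INZ16}.

\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:smdp}
For any constant $\delta>0$, there is a randomized polynomial time $O(\log^{1+\delta}n)$-approximation algorithm for \smdp.
\end{theorem}

The policy is a controller with polynomially many internal states. No $O(\log^{1-\delta}n)$-approximation exists unless NP has randomized quasi-polynomial time algorithms~\cite{CP05,HK03}. So Theorem~\ref{thm:smdp} determines the exponent of the logarithm.

\begin{theorem}\label{thm:smlsc}
For any constant $\delta>0$, there is an adaptive $O((1+\gamma)(1+\log\frac1\eps)\log^{1+\delta}n)$-approximation algorithm for \smlsc{} on $\gamma$-returnable processes. Its expected computation time is polynomial.
\end{theorem}

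This answers the question of~\cite{INZ16}, with a ratio that is a logarithmic factor better than their bound for deterministic \mlsc. Group Steiner Tree with $k$ groups is the case $m=1$, $\eps=1/k$. Its $\log^{2-\delta}n$ hardness~\cite{HK03} shows that the product in Theorem~\ref{thm:smlsc} is nearly tight.

Both theorems follow from one prize-collecting statement, Theorem~\ref{thm:core}. Its algorithm builds plans backwards in time and credits each state with its expected marginal value over what the plan will collect \emph{later}. This accounts for the algorithm's own value exactly. The danger is that, at every state of an optimal trajectory, our plan happens to have a future that makes this state worthless. We show that the total damage is small if the distribution of that future rarely changes along the trajectory. Two ideas enforce this.

The first is to \emph{pay a bonus for entropy}. If two equally good plans have very different futures, their mixture has more entropy than they do, and we give it an artificial bonus. A large change of future along the optimal trajectory then forces a gain in score, which pays for the damage. We do this at every time scale. The bonuses of all scales are charged to one budget, namely the $O(\log n)$ bits needed to describe one future step. This budget is the logarithm in our ratio.

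The second is to \emph{share recursive calls between plans with similar futures}. To detect a slow change of future without giving up rewards on the way, we make a recursive call that remembers a reference future. One call per reference would take quasi-polynomial time. Instead we cover the futures by balls in the Hellinger distance and confine each call to the states in its ball. The radii are chosen so that the balls can overlap heavily only if they are small. The recursion then has polynomial size.

\subsection{Previous Work}

Azar and Gamzu~\cite{AG11} introduced Submodular Ranking, which is \mlsc{} on a uniform metric. The $O(\log\frac1\eps\log^{2+\delta}n)$ bound of~\cite{INZ16} for general metrics uses an orienteering algorithm derived from~\cite{CZ05}. Poly-logarithmic ratios for adaptive routing are known when the randomness is an explicit list of scenarios and movement is deterministic~\cite{NKN20,TGN23}. Independent items generate exponentially many scenarios.

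Wang et al.~\cite{WZCGS20} and Prajapat et al.~\cite{PMZK24} introduced \smdp. The closest result is due to Rohwedder and Zenklusen~\cite{RZ26}, who obtain $O(\log H)$ in time $n^{O(\log H)}$ and $O(H^\delta)$ in polynomial time. For deterministic transitions, Chekuri and P\'al~\cite{CP05} gave a logarithmic ratio in quasi-polynomial time. Rohwedder~\cite{Roh26} recently reached $2^{O(\sqrt{\log n\log\log n})}$ in polynomial time. He also saves time by sharing recursive calls, using a decomposition into rooted subgraphs. That method relies on being able to walk to a chosen root, which random transitions do not allow.

Several ingredients come from elsewhere. Our choice among $O(\log\log n)$ radii follows Seymour's region growing~\cite{Sey95}, and bounding a recursion by powers of the sizes of overlapping pieces appears in the work of Bartal and Mendel~\cite{BM04}. Entropy budgets are familiar from correlation rounding~\cite{BRS11}, and stable selection from nested convex sets is studied in~\cite{BKLLS20}. The reduction behind Theorem~\ref{thm:smlsc} combines the residual function of~\cite{AG11}, the phase analysis of~\cite{INZ16}, and an adaptivity gap from~\cite{GNS17,BSZ19}.

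\subsection{Organization}

Section~\ref{sec:core} proves the prize-collecting theorem and contains most of the work. Sections~\ref{sec:smdp} and~\ref{sec:latency} derive Theorems~\ref{thm:smdp} and~\ref{thm:smlsc} from its statement. They are independent of each other.

\section{Prize-Collecting Submodular Planning}\label{sec:core}

In this section the process has $n$ states, and it is either acyclic or has positive costs. We are given terminal values $T:V\to\mathbb{Q}$ and a function $f:2^V\to[0,1]$ with $f(\emptyset)=0$. It is enough that we can sample $[0,1]$-valued set functions whose expectation is $f$.

\begin{theorem}\label{thm:core}
For any constant $\delta>0$ there are $\alpha=O(\log^{1+\delta}n)$ and a randomized polynomial time algorithm that returns, for every state $v$, a policy $\pi_v$ starting at $v$ and a number $s_v$ such that every policy $O$ starting at $v$ satisfies
\[
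\Ex[\alpha f(\pi_v)+T(\pi_v)-c(\pi_v)]\ \ge\ s_v\ \ge\ \Ex[f(O)+T(O)-c(O)]-\tfrac18 .
\]
The failure probability can be made $2^{-k}$ at the cost of a factor polynomial in $k$ in the running time.
\end{theorem}

\paragraph{Parameters.} By adding isolated states, assume that $n$ is large in terms of $\delta$. Let $\xi=1/160$. We choose:
\begin{itemize}
\item $\beta\ge8$, a power of two with $\beta=\Theta(\log^{\delta/2}n)$, and $b_\ell=\beta^\ell$;
\item $K=\beta^h$, the least power of $\beta$ with $K\ge n/\xi$;
\item $\mu$, the least positive integer with $3h^2\beta^{-\mu/2}\le\xi$, so that $\mu=O(1/\delta)$;
\item $C=2^{\lceil8/\delta\rceil}$ and $\Lambda=4(\log_2 4nK)^{4/\log_2C}=O(\log^{\delta/2}n)$;
\item $N=n^{O(1)}$, the bound on the number of plans in Lemma~\ref{lem:time}, taken with $N\ge K$;
\item $1/\kappa=\lceil8\beta\Lambda(\mu+2)\ln N/\xi\rceil$ and $\alpha_0=12\cdot2^\mu/\kappa$, both $O(\log^{1+\delta}n)$.
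\end{itemize}
We multiply $f$ by $K/2$, and we multiply $T$ and $c$ by $K/4$. These scaled quantities are used until the last step of the proof.

\subsection{Plans}

We divide a trajectory into $K$ \emph{legs}. A leg is any policy, including the one that stops at once. The end of the $t$-th leg is \emph{tick} $t$. A \emph{position} is a pair $(v,t)$ with $v\in V$ and \emph{time} $t\in\{0,\dots,K\}$.

Given values $\varphi$ on the states, finding a leg that maximizes $\Ex[\varphi(\text{last state})-\text{cost}]$ is a stochastic shortest path problem. A deterministic stationary policy is optimal among all policies and can be found by linear programming~\cite{BT91}. Its expected cost and the distribution of its last state are found by solving linear systems.

A \emph{plan} belongs to a position and describes how to continue from there. Plans are built from older plans and are never modified. Each plan $\pi$ has a \emph{score} $s(\pi)$. There are three kinds.
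\begin{itemize}
\item The \emph{final plan} at $(v,K)$ stops. Its score is $T(v)$.
\item The \emph{mixture} $\mix(\pi,\pi';G)$ of two plans at the same position follows each with probability $1/2$. Its score is $\frac12s(\pi)+\frac12s(\pi')+G$. We call $G\ge0$ its \emph{bonus}.
\item A \emph{step plan} at $(v,t-1)$ consists of a leg and, for every state $v'$, a plan at $(v',t)$. It runs the leg and continues with the plan $z$ for the state reached. We call $z$ the \emph{entry} at tick $t$. On entering $z$, it \emph{marks} the current state with probability $\theta(z)$. Its score is $\Ex[\rw(z)+s(z)-\text{cost of the leg}]$.
\end{itemize}
It remains to define $\theta$ and the reward $\rw$. Let $S(\pi)$ be the random set of states marked in a run of $\pi$. For a plan $z$ at state $v$, let $r(z)=\Ex f(v\mid S(z))$. When $z$ is created, we compute by sampling an estimate $\hat r(z)\in[r(z),r(z)+\xi]$. This is the only use of randomness in the construction, and we assume from now on that all estimates are in range. Set
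\[
\rw(z)=\min\{1,\hat r(z)\},\qquad \theta(z)=\frac{1}{\alpha_0\max\{1,\hat r(z)\}} .
\]
Then
\begin{equation}\label{eq:theta}
\rw(z)-\xi\ \le\ \alpha_0\,\theta(z)r(z)\ \le\ 1 .
\end{equation}

A run is a Markov chain on plans, and the marks do not influence it. Let $p^\pi(z)$ be the probability that $z$ is an entry in a run of $\pi$. For each tick $t$ after the time of $\pi$, the restriction $p^\pi_t$ of $p^\pi$ to plans of time $t$ is a probability distribution. Adding up marginal values from the last tick backwards gives
\begin{equation}\label{eq:value}
\Ex f(S(\pi))=\sum_zp^\pi(z)\,\theta(z)r(z).
\end{equation}

\paragraph{Blocks and distances.} A \emph{block} of level $\ell$ is a set of times $J=[ib_\ell,(i+1)b_\ell)\subseteq[0,K)$, with $i$ an integer. If $\ell\ge1$, it splits into $\beta$ \emph{child} blocks of level $\ell-1$. Put $\tau(J)=(i+2)b_\ell$. The \emph{window} of $J$ is the set of ticks
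\[
F(J)=\big(\tau(J),\ \tau(J)+2\beta^\mu b_\ell\big]\cap[1,K].
\]
For plans with times in $J$, define the pseudometric $d_J$ by
\[
d_J(\pi,\pi')^2=\sum_{t\in F(J)}\Big\|\sqrt{p^\pi_t}-\sqrt{p^{\pi'}_t}\Big\|_2^2 .
\]
We treat square roots as exact. Computing them to polynomially many bits changes only the constants below.

\subsection{Algorithm}

Recursive calls are shared using the following covering lemma. Balls are closed, and their sizes count multiplicities.

\begin{lemma}\label{lem:cover}
Let $X$ be a multiset of $M\le2nK$ points in a pseudometric space, let $Y\subseteq X$, and let $b>0$. In polynomial time we can choose centres $x\in Y$ with radii $r_x$, and assign each point of $Y$ to a centre $x$ within distance $r_x$, so that $b/\Lambda\le r_x^2\le b/4$ and
\[
\sum_x|X\cap\mathrm{Ball}(x,2r_x)|^C\ \le\ (1+\log_2\log_22M)\,(2M)^C .
\]
\end{lemma}
\begin{proof}
Let $r_i=4^{-i}\sqrt b/2$ and $\nu_i(y)=|X\cap\mathrm{Ball}(y,2r_i)|/(2M)$. These numbers lie in $[\frac1{2M},\frac12]$. The \emph{type} of $y\in Y$ is the least $i\ge0$ with $\nu_{i+1}(y)\ge\nu_i(y)^C$. If all indices below $i$ fail this test, then $\nu_i(y)\le2^{-C^i}$. So the type exists and satisfies $C^i\le\log_22M$. This bounds the number of types and gives $r_i^2\ge b/\Lambda$.

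For each $i$, take as centres a maximal set of points of type $i$ with pairwise distances greater than $r_i$, and give them radius $r_i$. Every point of type $i$ is within $r_i$ of one of them. Their balls of radius $r_i/2=2r_{i+1}$ are disjoint. Hence $\sum_x\nu_i(x)^C\le\sum_x\nu_{i+1}(x)\le1$.
\end{proof}

A call of Algorithm~\ref{alg:improve} receives a block $J$ of level $\ell$, a \emph{region} $Q$ of positions with times in $J$, and a \emph{default} plan $D(u)$ for every position $u$. It returns a plan for every position, equal to the default outside $Q$. A \emph{best step plan into $D$} is a step plan of maximum score among those whose entries are defaults. We use
\[
G_\ell=4\kappa b_{\ell+1}\ \ (\ell<h),\qquad G_h=K,\qquad q_\ell=\beta+\frac{G_\ell}{\kappa b_\ell}.
\]

\begin{algorithm}[ht]
\caption{$\imp(\ell,J,Q,D)$}\label{alg:improve}
\begin{algorithmic}[1]
\State If $Q=\emptyset$, return $D$. If $\ell=0$, return a best step plan into $D$ at each $u\in Q$.
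\State $P_0\gets D$.
\For{round $j=1,\dots,q_\ell$}
 \State $P_j\gets D$. Declare all positions of $Q$ active.
 \While{some position is active}\label{line:pass}
  \For{each child $J'$ of $J$ that contains the time of an active position}
   \State Let $R$ be the set of positions of $Q$ with time in $J'$.
   \State Let $Y=\{P_j(u):u\in R\text{ active}\}$ and $X=Y\uplus\{P_{j-1}(u):u\in R\}$.
   \State Apply Lemma~\ref{lem:cover} to $X$ and $Y$, with distance $d_{J'}$ and $b=b_{\ell-1}$.
   \For{each centre $x$}
    \State $Q'\gets\{u\in R:d_{J'}(P_{j-1}(u),x)\le2r_x\}$.
    \State $D'\gets P_{j-1}$, except that $D'(u)=\mix(P_{j-1}(u),P_{j-1}(u);G_{\ell-1})$ for $u\in R\setminus Q'$.\label{line:exit}
    \State $\sigma\gets\imp(\ell-1,J',Q',D')$. We call $x$ the \emph{centre} of this call.
    \For{each active $u\in R$ whose plan was assigned to $x$}
     \If{$s(\sigma(u))\le s(P_j(u))+\kappa b_\ell$} deactivate $u$; it is \emph{settled} by this call.
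     \Else
      \State $P_j(u)\gets\mix(P_j(u),\sigma(u);0)$.\label{line:mix}
      \State While $d_J(P_j(u),D(u))^2>b_\ell$, set $P_j(u)\gets\mix(D(u),P_j(u);G_\ell)$.\label{line:retreat}
      \State If $s(P_j(u))\ge s(D(u))+G_\ell$, deactivate $u$; it is \emph{saturated}.
     \EndIf
    \EndFor
   \EndFor
  \EndFor
 \EndWhile
\EndFor
\State Return $P_{q_\ell}$.
\end{algorithmic}
\end{algorithm}

The \emph{top call} has level $h$, block $[0,K)$, and all positions of time less than $K$ as its region. Its defaults are the final plans at time $K$ and, going backwards in time, best step plans into the defaults already built. We write $\pi_v$ for its output at $(v,0)$. The window of the top block is empty, so the loop in Line~\ref{line:retreat} never runs in the top call.

Two invariants follow directly from the algorithm. First, $s(P_j(u))\ge s(D(u))$ always holds. Hence one execution of the loop body in Line~\ref{line:retreat} is enough to saturate $u$. Second, consider a call of level $1\le\ell<h$ with centre $x$. Its defaults on $Q$ are within distance $\sqrt{b_\ell}$ of $x$, and Line~\ref{line:retreat} keeps its plans within $\sqrt{b_\ell}$ of the defaults. Therefore
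\begin{equation}\label{eq:near}
d_J(P_j(u),x)^2\le4b_\ell\qquad\text{for all $j$ and all $u\in Q$,}
\end{equation}
except during the execution of Lines~\ref{line:mix} and~\ref{line:retreat}. In particular, the centres of its recursive calls satisfy the same bound.

\subsection{Analysis}

We first bound the running time. We then show that the bonuses inflate the score only slightly (Lemma~\ref{lem:bonus}), and that the score is almost as large as the value of any policy (Lemmas~\ref{lem:follow} and~\ref{lem:overlap}).

\begin{lemma}\label{lem:time}
The algorithm creates at most $N=n^{O(C)}$ plans and runs in polynomial time.
\end{lemma}
\begin{proof}
Squared Hellinger distance is convex, so each iteration of Line~\ref{line:retreat} at least halves $d_J(P_j(u),D(u))^2$. This quantity starts at no more than $4\beta^\mu b_\ell$, so there are $O(\mu\log\beta)$ iterations.

A position that stays active during a pass of Line~\ref{line:pass} gains at least $\kappa b_\ell/2$ in score. So a round has at most $2G_\ell/(\kappa b_\ell)+1$ passes. Below the top there are thus $5\beta$ rounds of at most $8\beta+1$ passes. At the top both numbers are $O(1/\kappa)$, which is less than $n$.

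By Lemma~\ref{lem:cover}, the recursive calls of one pass satisfy $\sum|Q'|^C\le O(\log\log n)\cdot(4|Q|)^C$. Consider the sum of $|Q|^C$ over all calls of a level. For large $n$, it grows by a factor of at most $\beta^4$ from one level to the next, apart from a factor $n^{O(1)}$ at the top. Since $\beta^h=K$, the number of calls with a non-empty region is at most $(nK)^CK^4n^{O(1)}$. Each of them creates $n^{O(1)}$ plans and recursive calls.

The vectors $p^\pi$ and the scores are computed by recursion over the plans, and have polynomial bit length. To estimate $r(z)$ we simulate the chain on plans, drawing the last state of each leg from its known distribution. As $f\le K$, Hoeffding's inequality shows that polynomially many samples suffice.
\end{proof}

\begin{lemma}\label{lem:bonus}
The expected sum of the bonuses met in a run of $\pi_v$ is at most $\xi K$.
\end{lemma}
\begin{proof}
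Let $H_t(\pi)$ be the entropy of $p^\pi_t$ if the time of $\pi$ is less than $t$, and $0$ otherwise. Let $I_t(\pi)=H_t(\pi)-\Ex H_t(\pi')$, where $\pi'$ is the next plan in a run of $\pi$. Concavity of entropy gives $I_t(\pi)\ge0$. Along a run of $\pi_v$ these terms telescope in expectation, so
\begin{equation}\label{eq:budget}
\Ex\sum_{\pi\text{ in the run}}\ \sum_{t=1}^KI_t(\pi)\ \le\ K\ln N .
\end{equation}
Suppose that we run a plan $\pi$ with time in a block $J$, and stop at a random plan $\pi'$ whose time is at most the right endpoint of $J$. For $t\in F(J)$ we have $p^\pi_t=\Ex\,p^{\pi'}_t$. So the expected sum of $I_t$ over the plans before $\pi'$ is $H_t(\pi)-\Ex H_t(\pi')=\Ex\,\mathrm{KL}(p^{\pi'}_t\,\|\,p^\pi_t)$. Call the sum of these quantities over $t\in F(J)$ the \emph{information} of this part of the run. Since $\mathrm{KL}(p\|q)\ge\|\sqrt p-\sqrt q\|_2^2$,
\begin{equation}\label{eq:info}
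\text{information}\ \ge\ \Ex\,d_J(\pi',\pi)^2 .
\end{equation}

\emph{Bonuses from Line~\ref{line:retreat}.} Such a mixture $\pi$ combines two plans $\pi_1,\pi_2$ with $d_J(\pi_1,\pi_2)^2>b_\ell$, where $\ell<h$. The information of its single transition is at least
\[
\tfrac12d_J(\pi_1,\pi)^2+\tfrac12d_J(\pi_2,\pi)^2\ \ge\ \tfrac14d_J(\pi_1,\pi_2)^2\ >\ b_\ell/4 .
\]
So its bonus $G_\ell=4\kappa\beta b_\ell$ is at most $16\kappa\beta\le8\kappa\beta\Lambda$ times this information.

\emph{Bonuses from Line~\ref{line:exit}.} Consider a recursive call with level $\ell$, block $J$, centre $x$ and defaults $D'$. A run can reach the plans created inside this call, or the bonus plans among $D'$, only through a mixture $\pi=\mix(\pi_1,\sigma(u);0)$ made by the caller in Line~\ref{line:mix}. Here $d_J(\pi_1,x)\le r_x$.

Define an \emph{episode} of level $\ell$ to start at such a mixture $\pi$. If the run moves to $\pi_1$, the episode ends there. Otherwise it ends at the first default $\pi_2$ of the call that the run reaches. In the second case, let $\phi$ be the probability that $\pi_2$ is one of the bonus plans made for this call in Line~\ref{line:exit}. Such a plan has $d_J(\pi_2,x)>2r_x$, and hence $d_J(\pi_1,\pi_2)>r_x$. By~\eqref{eq:info}, the information of the episode is at least
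\[
\tfrac12d_J(\pi_1,\pi)^2+\tfrac12\Ex\,d_J(\pi_2,\pi)^2\ \ge\ \tfrac14\Ex\,d_J(\pi_1,\pi_2)^2\ \ge\ \frac{\phi\,b_\ell}{4\Lambda}.
\]
The expected bonus that it causes is $\phi G_\ell/2$, which is at most $8\kappa\beta\Lambda$ times its information.

\emph{Summing up.} Episodes of the same level do not overlap in a run. Suppose that a plan of time $t'$ is charged for tick $t$ by an episode of level $\ell$. Then $b_\ell<t-t'\le(2\beta^\mu+2)b_\ell$, which holds for at most $\mu+1$ values of $\ell$. The first kind of bonus charges the same term at most once more. So each term of~\eqref{eq:budget} is charged at most $\mu+2$ times, and the expected total bonus is at most $8\kappa\beta\Lambda(\mu+2)K\ln N\le\xi K$.
\end{proof}

\paragraph{The benchmark.} Fix a policy $O$ starting at $v$. We cut it into $K$ legs as follows. Maintain a set $A$ of \emph{retained} states, initially empty. Whenever $O$ is at a state $o$ with $w=f(o\mid A)\ge1$, end the current leg, spend $\lfloor w\rfloor$ ticks in total at $o$ using empty legs, and then add $o$ to $A$. These ticks are called \emph{units}. When $O$ stops, end the current leg and spend the remaining ticks there.

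Let $U$ be the number of units. Then $U\le f(V)\le K/2$, so there are enough ticks. At the end $U\ge f(A)/2$, and every other visited state has marginal value below $1$ over $A$. Hence
\begin{equation}\label{eq:units}
U\ \ge\ (f(O)-n)/2 .
\end{equation}

\paragraph{Traversals.} We now track $O$ through the recursion. The \emph{traversal} of a call starts at the current position of $O$ and ends at once if that position is outside the region. Otherwise it proceeds as follows.
\begin{itemize}
\item At level $0$, let $O$ run its next leg, say up to tick $t$, and end. Write $z_t$ for the default of this call at the position reached.
\item At level $\ell\ge1$, start with $j=q_\ell$ and repeat the following. Let $u$ be the current position. End if $u\notin Q$, or $j=0$, or $u$ was saturated in round $j$. Otherwise traverse the recursive call that settled $u$ in round $j$, and decrease $j$ by one. We call this a \emph{phase} of level $\ell$.
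\end{itemize}
For a traversal, let $u^*$ be its last position and $L$ its number of ticks. Let $\Phi$ be the sum of $\kappa b_i$ over all phases in it, including nested ones, where $i$ is the level of the phase. Finally let
\[
Z\ =\ \sum_{\text{ticks $t$ of the traversal}}\rw(z_t)\ -\ (\text{cost paid by $O$ in the traversal})\ +\ \Phi .
\]

\begin{lemma}\label{lem:follow}
Consider a call $(\ell,J,Q,D)$ with output $\sigma$, and a traversal of it that starts at $u$. Conditioned on any earlier history of $O$,
\[
s(\sigma(u))\ \ge\ \Ex\big[s(D(u^*))+G_\ell\one[u^*\in Q]+Z-3\kappa\beta\ell L\big]-6\kappa b_\ell .
\]
\end{lemma}
\begin{proof}
If $u\notin Q$, then $\sigma(u)=D(u)$ and the claim is trivial. If $\ell=0$, it holds because a best step plan is at least as good as the next leg of $O$, and $u^*\notin Q$. We proceed by induction on $\ell$.

Consider a phase that starts at $u_1$ in round $j$, traverses a call $(\ell-1,J',Q',D')$, and ends at $u_2$. Call the phase \emph{good} if $u_2\in Q$ and the time of $u_2$ lies in $J'$. In that case either $u_2\in Q'$, or $D'(u_2)$ carries the bonus of Line~\ref{line:exit}. So in all cases
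\[
s(D'(u_2))+G_{\ell-1}\one[u_2\in Q']=s(P_{j-1}(u_2))+4\kappa b_\ell\one[\text{good}].
\]
Let $L'$ be the number of ticks in the phase. Let $Z'$ be the contribution of the phase to $Z$, which includes its own term $\kappa b_\ell$. We combine the induction hypothesis with the fact that $u_1$ was settled, and use $6b_{\ell-1}\le b_\ell$. This gives
\[
s(P_j(u_1))\ \ge\ \Ex\big[s(P_{j-1}(u_2))+Z'-3\kappa\beta(\ell-1)L'+4\kappa b_\ell\one[\text{good}]-3\kappa b_\ell\big].
\]
Suppose that the traversal has $g$ good phases and $g'$ other phases, and ends with round index $j^*$. Chaining the inequalities over the phases gives
\[
s(\sigma(u))\ \ge\ \Ex\big[s(P_{j^*}(u^*))+\kappa b_\ell\,g+Z-3\kappa\beta(\ell-1)L-3\kappa b_\ell\,g'\big].
\]
A phase that is not good either is the last one or ends at the right endpoint of a child block. Thus $g'\le L/b_{\ell-1}+2$, and $3\kappa b_\ell g'\le3\kappa\beta L+6\kappa b_\ell$.

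It remains to check that $s(P_{j^*}(u^*))+\kappa b_\ell g\ge s(D(u^*))+G_\ell\one[u^*\in Q]$. This is clear if $u^*\notin Q$ or $u^*$ is saturated. Otherwise $j^*=0$ and $u^*\in Q$. Then there were $q_\ell$ phases and none of them left $Q$, so $g'\le\beta$ and $\kappa b_\ell g\ge G_\ell$.
\end{proof}

The term $\Phi$ was set aside to pay for the units on which the reward is less than $1$. The next lemma shows that it is enough.

\begin{lemma}\label{lem:overlap}
For every outcome of $O$, the units $t$ in the traversal of the top call satisfy
\[
\sum_t(1-\rw(z_t))\ \le\ \Phi+\xi K .
\]
\end{lemma}
\begin{proof}
Fix the outcome of $O$. All expectations in this proof are over runs of plans.

\emph{Step 1: the loss is linear in $p^{z_t}$.} Let unit $t$ be spent at state $o$. Let $A$ be the set retained before $o$, and let $w=f(o\mid A)$. For a plan $z$ at state $v'$, define
\[
a_t(z)=\frac{\theta(z)}{w}\;\Ex\Big[f\big(o\mid A\cup S(z)\big)-f\big(o\mid A\cup S(z)\cup\{v'\}\big)\Big]\ \ge0 .
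\]
Add the marked states of a run one at a time, starting from the last tick. By the Markov property, every plan $\pi$ satisfies
\begin{equation}\label{eq:linear}
\langle p^\pi,a_t\rangle=1-\frac{\Ex f(o\mid A\cup S(\pi))}{w}\ \in[0,1].
\end{equation}
Since $w\ge1$, for $\pi=z_t$ the fraction is at most $\min\{1,r(z_t)\}$. Therefore $1-\rw(z_t)\le\langle p^{z_t},a_t\rangle$.

State $o$ accounts for at most $w$ units. Let $A^*$ be the final retained set. Summing over the retained states in order, and using~\eqref{eq:theta}, we get for every $z$
\begin{equation}\label{eq:column}
\sum_ta_t(z)\ \le\ \theta(z)\,\Ex\big[f(A^*\mid S(z))-f(A^*\mid S(z)\cup\{v'\})\big]\ \le\ \theta(z)r(z)\ \le\ \frac1{\alpha_0}.
\end{equation}

\emph{Step 2: a chain of centres.} Fix a unit $t<K$; for $t=K$ there is no loss. The leg that ends at tick $t$ is run inside nested traversals of calls of levels $0,\dots,h$. Let $J_i$ be their blocks and, for $i<h$, let $x_i$ be their centres. Their regions are nested. Let $\ell\ge1$ be the lowest level whose region contains the position $u$ of $O$ at tick $t$. All lower traversals end at $u$, so the current phase of level $\ell$ ends at tick $t$. Moreover, $z_t$ is one of the plans $P_j(u)$ of the level $\ell$ call, possibly with a bonus attached. A bonus does not change the vector $p$.

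Put $y_i=x_i$ for $\ell\le i<h$ and $y_{\ell-1}=z_t$. By~\eqref{eq:near},
\begin{equation}\label{eq:link}
d_{J_k}(y_{k-1},y_k)^2\le4b_k\qquad(\ell\le k<h).
\end{equation}
Put $\tau_{\ell-1}=t$ and $\tau_i=\tau(J_i)$ for $i\ge\ell$. The segments $\Sigma_i=(\tau_{i-1},\tau_i]\cap[1,K]$, for $\ell\le i\le h$, partition the ticks after $t$. Also $\tau_i-t\le2b_i$.

For $\ell\le k\le h$, define a non-negative vector $g_k$ on plans. On plans with time in $\Sigma_k$ it equals $p^{y_{k-1}}$. On plans with time in $F(J_k)$ it equals $(\sqrt{p^{y_{k-1}}}-\sqrt{p^{y_k}})^2$; this case does not occur for $k=h$. Elsewhere it is zero. By~\eqref{eq:link}, $\|g_k\|_1\le2b_k+4b_k=6b_k$. We claim that
\begin{equation}\label{eq:chain}
\langle p^{z_t},a_t\rangle\ \le\ \xi+2^\mu\sum_{k=\ell}^h\langle g_k,a_t\rangle .
\end{equation}

Fix a non-empty segment $\Sigma_i$, and let $\lambda(y)$ be the part of $\langle p^y,a_t\rangle$ that comes from plans with time in $\Sigma_i$. We pass from $\lambda(y_{\ell-1})$ to $\lambda(y_{i-1})$ along the links $k=\ell,\dots,i-1$. There are two cases.

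Suppose that $k<i-\mu$. Then $\tau_{i-1}-\tau_k\ge b_{i-1}-b_k\ge\beta^\mu b_k/2$, so at least $\beta^\mu b_k/2$ ticks of $F(J_k)$ come before $\Sigma_i$. By~\eqref{eq:link}, at one of these ticks the entry distributions of $y_{k-1}$ and $y_k$ have squared Hellinger distance at most $8\beta^{-\mu}$. Their total variation distance is then at most $3\beta^{-\mu/2}$. By the Markov property, $\lambda(y)$ is the expectation of $\lambda(z)$ over the entry $z$ at this tick, and $\lambda(z)\in[0,1]$ by~\eqref{eq:linear}. Hence $\lambda(y_{k-1})\le\lambda(y_k)+3\beta^{-\mu/2}$.

Suppose that $k\ge i-\mu$. Then $\tau_i-\tau_k\le2b_i\le2\beta^\mu b_k$, so $\Sigma_i\subseteq F(J_k)$. The inequality $p\le2p'+2(\sqrt p-\sqrt{p'})^2$ gives
\[
\lambda(y_{k-1})\ \le\ 2\lambda(y_k)+2\langle g_k|_{\Sigma_i},a_t\rangle .
\]

The links of the first kind come first, and there are at most $\mu$ links of the second kind. Finally, $\lambda(y_{i-1})=\langle g_i|_{\Sigma_i},a_t\rangle$. Therefore
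\[
\lambda(z_t)\ \le\ 3h\beta^{-\mu/2}+2^\mu\sum_{k=\ell}^i\langle g_k|_{\Sigma_i},a_t\rangle .
\]
Summing over the at most $h$ segments proves~\eqref{eq:chain}.

\emph{Step 3: summing over units.} Assign $g_k$ to the phase of level $k$ that contains the leg ending at tick $t$. If $k>\ell$, the vector $g_k$ is determined by that phase and does not otherwise depend on $t$. If $k=\ell$, then $t$ is the last tick of the phase. So, as $t$ varies, a phase of level $k$ is assigned at most two distinct vectors. By~\eqref{eq:column}, each of them contributes at most $2^\mu\cdot6b_k/\alpha_0$ to the sum of~\eqref{eq:chain} over all units. The phase thus contributes at most $12\cdot2^\mu b_k/\alpha_0=\kappa b_k$, which is its term in $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The score of $\pi_v$ is the expectation of its rewards, bonuses and terminal value, minus its cost. Every marked state is visited. So~\eqref{eq:theta}, \eqref{eq:value} and Lemma~\ref{lem:bonus} give
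\begin{equation}\label{eq:upper}
s(\pi_v)\ \le\ \Ex[\alpha_0f(\pi_v)+T(\pi_v)-c(\pi_v)]+2\xi K .
\end{equation}

For the lower bound, apply Lemma~\ref{lem:follow} to the top call. Its defaults are best step plans and rewards are non-negative. So $s(D(u^*))$ is at least the conditional expectation of $T(O)$ minus the remaining cost of $O$. If the traversal ends before tick $K$, then $u^*\in Q$, and the term $G_h=K$ is at least the number of remaining units. Lemma~\ref{lem:overlap} accounts for the other units. Since $3\kappa\beta h+6\kappa\le\xi$, we obtain
\[
s(\pi_v)\ \ge\ \Ex[U+T(O)-c(O)]-2\xi K .
\]
With~\eqref{eq:units} and $n\le\xi K$, this gives
\begin{equation}\label{eq:lower}
s(\pi_v)\ \ge\ \Ex[\tfrac12f(O)+T(O)-c(O)]-3\xi K .
\end{equation}
Let $s_v=\frac4K(s(\pi_v)-2\xi K)$ and $\alpha=2\alpha_0$. After undoing the scaling, \eqref{eq:upper} and~\eqref{eq:lower} are the two inequalities of the theorem, because $20\xi=1/8$.
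\end{proof}

\section{Submodular Markov Decision Processes}\label{sec:smdp}

In this section we prove Theorem~\ref{thm:smdp}. Create a root, a state for each pair (state, step), and a state for each triple (state, action, step). This gives an acyclic process with $O(n)$ states and zero costs. The objective becomes a monotone submodular function $f$ of the visited states, and we may subtract $f(\emptyset)$. A policy that stops early can be extended arbitrarily without losing value. Let $\opt$ be the optimal value.

Theorem~\ref{thm:core} has an additive error, which matters if most of $\opt$ comes from rare events. We remove it by working in \emph{epochs} with growing value scales.

Let $B$ be the maximum over $v$ of $f(\{v\})$ times the largest probability with which $v$ can be reached. Then $B\le\opt$, and $B=0$ only if $\opt=0$. Assume $B>0$. Let $e_0=\lfloor\log_2(B/8)\rfloor$, and let $e_1\ge e_0$ be the least integer with $2^{e_1}>f(V)$. The difference $e_1-e_0$ is polynomial in the input length.

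For $e=e_1,e_1-1,\dots,e_0$, apply Theorem~\ref{thm:core}, scaled by $2^e$, to the function $f_e=\min\{f,2^e\}$ with terminal values
\[
T_{e_1}=0,\qquad T_e(v)=\max\{0,\ s^{e+1}_v-2^{e+1}/8\}\quad(e<e_1).
\]
Here $\pi^e_v$ and $s^e_v$ denote the outputs for epoch $e$. They satisfy, for every policy $O$ from $v$,
\begin{equation}\label{eq:epoch}
\Ex[\alpha f_e(\pi^e_v)+T_e(\pi^e_v)]\ \ge\ s^e_v\ \ge\ \Ex[f_e(O)+T_e(O)]-2^e/8 .
\end{equation}
Our policy $\pi$ starts by running $\pi^{e_0}_r$ from the root $r$. When epoch $e$ ends at $v$, it continues with $\pi^{e+1}_v$ if $T_e(v)>0$, and stops otherwise.

\begin{lemma}\label{lem:epoch-lower}
$s^{e_0}_r\ge\opt/8$.
\end{lemma}
\begin{proof}
Cut an optimal policy $O$ into epochs $e_0,e_0+1,\dots$ as follows. Epoch $e$ is \emph{completed} as soon as the states visited in it, including its first state, have value at least $2^e$. The next epoch starts at the same state. Let $E\le e_1$ be the first epoch that is not completed.

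The states of a completed epoch $e$, without the last one, have value below $2^e$. All the states of epoch $E$ together have value below $2^E$. By subadditivity, $f(O)<2^{E+1}$. Applying the second inequality of~\eqref{eq:epoch} to each epoch in turn gives
\[
s^{e_0}_r\ \ge\ \Ex\Big[\sum_{e=e_0}^{E-1}2^e-\sum_{e=e_0}^{E}\frac{2^e}4\Big]\ \ge\ \Ex[2^{E-1}]-2^{e_0}\ \ge\ \frac{\opt}4-\frac{\opt}8 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smdp}]
Let $E$ be the last epoch run by $\pi$, and let $S_e$ be the set visited in epoch $e$. The first inequality of~\eqref{eq:epoch} gives
\[
s^{e_0}_r\ \le\ \Ex\Big[\alpha\sum_{e=e_0}^Ef_e(S_e)-\sum_{e=e_0+1}^E\frac{2^e}8\Big].
\]
Let $k=1+\lceil\log_28\alpha\rceil$. Each of the last $k$ epochs has $f_e(S_e)\le f(\pi)$. If there are earlier epochs, they contribute at most $\alpha2^{E-k+1}\le2^E/8$, which is cancelled by the second sum. Hence $\alpha k\,\Ex f(\pi)\ge\opt/8$ by Lemma~\ref{lem:epoch-lower}. Using Theorem~\ref{thm:core} with $\delta/2$ absorbs the factor $k=O(\log\log n)$.
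\end{proof}

\section{Stochastic Minimum Latency Submodular Cover}\label{sec:latency}

In this section we prove Theorem~\ref{thm:smlsc}. The algorithm makes round trips from the root. Each trip reacts to the random transitions but ignores the items it finds. The items are used when the next trip is planned.

Let $x$ be the set of items revealed so far, and let $U$ be the set of uncovered functions. Following~\cite{AG11}, define
\[
g(Y)=\sum_{i\in U}\frac{f_i(x\cup Y)-f_i(x)}{1-f_i(x)}\quad(Y\subseteq\Delta),\qquad F(S)=\frac{\Ex\,g(X_S)}{|U|}\quad(S\subseteq V).
\]
Here $X_S=\{X_v:v\in S\}$, and the expectation is over the unrevealed items. The function $F$ is monotone and submodular, takes values in $[0,1]$, and can be sampled. Let $\alpha$ be as in Theorem~\ref{thm:core}, and put $a=1+\ln\frac1\eps$.

\begin{algorithm}[ht]
\caption{Adaptive policy for \smlsc; it halts when $U=\emptyset$}\label{alg:latency}
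\begin{algorithmic}[1]
\For{stage $j=0,1,2,\dots$}
 \State $\lambda_j\gets1/(8(1+\gamma)2^j)$.
 \For{$\lceil16\alpha a\rceil$ iterations}
  \State Apply Theorem~\ref{thm:core} to the current $F$, with costs $\lambda_jc$ and terminal values $-\lambda_j\rho$.
  \State If $s_r>0$, run $\pi_r$ and then return to $r$ by a policy of least expected time.
 \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

The input to a call is determined by $j$ and by one of at most $(|\Delta|+1)^n$ partial realizations. Fix the random bits of the calls in advance, with failure probability $2^{-n-j-1}(|\Delta|+1)^{-n}$ for each call of stage $j$. With probability at least $1-2^{-n}$, every call that could ever be made succeeds. The guarantee of Theorem~\ref{thm:smlsc} is for the policy obtained in this event.

We use two known facts, and include their short proofs.

\begin{claim}[\cite{AG11}]\label{clm:log}
For each $i$ and each chain $Y_0\subseteq Y_1\subseteq\cdots$, the sum of $\frac{f_i(Y_k)-f_i(Y_{k-1})}{1-f_i(Y_{k-1})}$ over those $k$ with $f_i(Y_{k-1})<1$ is at most $a$.
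\end{claim}
\begin{proof}
The term that reaches value $1$, if there is one, equals $1$. The others sum to at most $\int_0^{1-\eps}\frac{dy}{1-y}=\ln\frac1\eps$.
\end{proof}

\begin{claim}[\cite{BSZ19}]\label{clm:gap}
Let a decision tree probe the set $S(X)$ when the independent items are $X$, and let $X'$ be an independent copy of $X$. For every monotone submodular $g$ with $g(\emptyset)=0$, we have $\Ex\,g(X_{S(X)})\le2\,\Ex\,g(X_{S(X')})$.
\end{claim}
\begin{proof}
We use induction on the depth. Let $v$ be probed first, and let $S'(\cdot)$ be the set probed by the subtree for the outcome $X'_v$. Since $X_v$ and $X'_v$ have the same distribution, the left side equals $\Ex\,g(\{X'_v\}\cup X_{S'(X)})$. By monotonicity, this is at most
\[
\Ex\,g(\{X_v,X'_v\})+\Ex\,g(X_{S'(X)}\mid\{X_v,X'_v\}).
\]
The first term is at most $2\Ex\,g(\{X_v\})$. By induction and submodularity, the second is at most $2\Ex\,g(X_{S'(X')}\mid\{X_v\})$. The sum of these two bounds is the right side.
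\end{proof}

Run an optimal policy on the same items as our algorithm, with independent transitions. Let $R_j$ be the number of functions that it has not covered by time $2^j$. Let $u_j$ be the expected size of $U$ at the start of stage $j$, where $U$ stays empty after the algorithm halts.

\begin{lemma}\label{lem:stage}
For every $j\ge0$ we have $u_{j+1}\le\frac14u_j+2\,\Ex R_j$. Moreover, the expected contribution of stage $j$ to the total cover time is at most $\alpha a\,u_j/\lambda_j$.
\end{lemma}
\begin{proof}
Fix an iteration of stage $j$ and condition on the history $\mathcal H$ before it. The unrevealed items still have their original product distribution.

Define a policy $O$ that ignores the real items. It draws its own copy of the unrevealed items, and simulates the optimal policy on this copy together with the items already revealed. It stops before any action that would end after time $2^j$. Then $c(O)\le2^j$. Returnability and optional stopping give $\Ex\,\rho(O)\le\gamma2^j$.

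Once the randomness of the transitions and of the optimal policy is fixed, the truncated optimal policy is a decision tree on the unrevealed items. Each function of $U$ that it covers contributes $1$ to $g$. So Claim~\ref{clm:gap} gives $|U|\cdot\Ex F(O)\ge\frac12(|U|-\Ex[R_j\mid\mathcal H])$. By Theorem~\ref{thm:core} and the choice of $\lambda_j$, we have $s_r\ge\Ex F(O)-\frac14$. Thus
\[
|U|\,s_r\ \ge\ \tfrac14|U|-\tfrac12\Ex[R_j\mid\mathcal H].
\]

Let $\Gamma$ be the value of $g$ on the items revealed in this iteration, and let $D$ be the duration of the iteration. The run of $\pi_r$ is independent of the unrevealed items. So if $s_r>0$, the first inequality of Theorem~\ref{thm:core} gives
\[
\alpha\,\Ex[\Gamma\mid\mathcal H]\ \ge\ |U|\,s_r+\lambda_j|U|\,\Ex[D\mid\mathcal H].
\]
If $s_r\le0$, then $\Gamma=D=0$. In both cases, after removing the conditioning,
\[
\alpha\,\Ex\Gamma\ \ge\ \tfrac14u_{j+1}-\tfrac12\Ex R_j\qquad\text{and}\qquad\alpha\,\Ex\Gamma\ \ge\ \lambda_j\Ex[\,|U|\,D\,].
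\]
These two bounds also hold when the algorithm may already have halted, since then $|U|=\Gamma=0$.

By Claim~\ref{clm:log}, the sum of $\Ex\Gamma$ over the iterations of the stage is at most $a\,u_j$. Summing the first bound over at least $16\alpha a$ iterations gives the recurrence. An iteration adds at most $|U|\,D$ to the total cover time, so summing the second bound gives the other statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smlsc}]
Every action takes time at least $1$, so $u_0\le\opt$. A function with cover time $t$ contributes at most $2t$ to $\sum_j2^jR_j$, so $\sum_j2^j\,\Ex R_j\le2\,\opt$. By Lemma~\ref{lem:stage}, every partial sum $\Sigma=\sum_{j\le k}2^ju_j$ satisfies
\[
\Sigma\ \le\ u_0+\tfrac12\Sigma+4\sum_j2^j\,\Ex R_j\ \le\ \tfrac12\Sigma+9\,\opt .
\]
Hence $\sum_j2^ju_j\le18\,\opt$, and the expected total cover time is at most
\[
\sum_j\frac{\alpha a\,u_j}{\lambda_j}\ \le\ 144(1+\gamma)\,\alpha a\cdot\opt .
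\]
Stage $j$ is reached with probability at most $u_j\le18\,\opt/2^j$. Visiting all reachable states one after another shows that $\log\opt$ is polynomial in the input length. So the expected time spent in the calls to Theorem~\ref{thm:core} is polynomial. Between calls, each action is chosen by a table lookup in the current plan.
\end{proof}

\section{Conclusion}

Random transitions do not change the exponent of approximability for submodular routing. It is $1$ for maximizing value, and covering or minimizing latency costs one more factor of $\log\frac1\eps$. The running time of our algorithm has exponent $2^{O(1/\delta)}$, so the result is a statement about complexity rather than a practical method. It remains open whether the factor $\log^\delta n$ can be removed in polynomial time, and whether $\log n$ can be replaced by $\log H$ as in the quasi-polynomial algorithm of~\cite{RZ26}.

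\begin{thebibliography}{99}
\bibitem{AG11} Y.~Azar and I.~Gamzu. Ranking with submodular valuations. In \emph{SODA}, 2011.
\bibitem{BRS11} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. In \emph{FOCS}, 2011.
\bibitem{BM04} Y.~Bartal and M.~Mendel. Multiembedding of metric spaces. \emph{SIAM Journal on Computing}, 34(1), 2004.
\bibitem{BT91} D.~P. Bertsekas and J.~N. Tsitsiklis. An analysis of stochastic shortest path problems. \emph{Mathematics of Operations Research}, 16(3), 1991.
\bibitem{BSZ19} D.~Bradac, S.~Singla, and G.~Zuzic. (Near) optimal adaptivity gaps for stochastic multi-value probing. In \emph{APPROX/RANDOM}, 2019.
\bibitem{BKLLS20} S.~Bubeck, B.~Klartag, Y.~T. Lee, Y.~Li, and M.~Sellke. Chasing nested convex bodies nearly optimally. In \emph{SODA}, 2020.
\bibitem{CZ05} G.~Calinescu and A.~Zelikovsky. The polymatroid Steiner problems. \emph{Journal of Combinatorial Optimization}, 9(3), 2005.
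\bibitem{CP05} C.~Chekuri and M.~P\'al. A recursive greedy algorithm for walks in directed graphs. In \emph{FOCS}, 2005.
\bibitem{GKR00} N.~Garg, G.~Konjevod, and R.~Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. \emph{Journal of Algorithms}, 37(1), 2000.
\bibitem{GB11} A.~Guillory and J.~Bilmes. Simultaneous learning and covering with adversarial noise. In \emph{ICML}, 2011.
\bibitem{GNS17} A.~Gupta, V.~Nagarajan, and S.~Singla. Adaptivity gaps for stochastic probing: submodular and XOS functions. In \emph{SODA}, 2017.
\bibitem{HK03} E.~Halperin and R.~Krauthgamer. Polylogarithmic inapproximability. In \emph{STOC}, 2003.
\bibitem{INZ16} S.~Im, V.~Nagarajan, and R.~van der Zwaan. Minimum latency submodular cover. \emph{ACM Transactions on Algorithms}, 13(1), 2016. arXiv:1110.2207.
\bibitem{NKN20} F.~Navidi, P.~Kambadur, and V.~Nagarajan. Adaptive submodular ranking and routing. \emph{Operations Research}, 68(3), 2020.
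\bibitem{PMZK24} M.~Prajapat, M.~Mutn\'y, M.~N. Zeilinger, and A.~Krause. Submodular reinforcement learning. In \emph{ICLR}, 2024.
\bibitem{Roh26} L.~Rohwedder. Approximating submodular orienteering via rooted subgraph decomposition. arXiv:2611.03212, 2026.
\bibitem{RZ26} L.~Rohwedder and R.~Zenklusen. Strong and compact policies for submodular Markov decision processes via LP-based submodular orienteering. arXiv:2609.15539, 2026.
\bibitem{Sey95} P.~D. Seymour. Packing directed circuits fractionally. \emph{Combinatorica}, 15(2), 1995.
\bibitem{TGN23} R.~Tan, R.~Ghuge, and V.~Nagarajan. Informative path planning with limited adaptivity. arXiv:2311.12698, 2023.
\bibitem{WZCGS20} R.~Wang, H.~Zhang, D.~S. Chaplot, D.~Garagi\'c, and R.~Salakhutdinov. Planning with submodular objective functions. arXiv preprint, 2020.
\end{thebibliography}
\end{document}
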